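\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title[Szeg\H o Integrals and Lieb-Thirring Sums]{Szeg\H o Integrals and Lieb-Thirring Sums of Arbitrary Order for Jacobi Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Jacobi matrix with $a_n\to1$ and $b_n\to0$, eigenvalues $E_j$ outside $[-2,2]$, and a.c.~spectral density $\mu'$. For every real $s\ge0$ we find all coefficients for which
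\[
\int_{-2}^2\ln(\mu'(x))(4-x^2)^{s-1/2}\,dx>-\infty
\quad\text{and}\quad
\sum_j(|E_j|-2)^{s+1/2}<\infty .
\]
The sequences $a_n-1$ and $b_n$ must lie in the intersection (if $s\ge1$) or the sum (if $s\le1$) of $\ell^{s+1}$ and the homogeneous Sobolev space of order $s-1$. When $a_n-1\in\ell^{s+1}$, we also obtain a necessary and sufficient condition for each of the two inequalities alone. In that case, which includes discrete Schr\"odinger operators, the first inequality implies the second.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Throughout this paper
\[
J=\begin{pmatrix}
b_1&a_1&0&\dots\\
a_1&b_2&a_2&\dots\\
0&a_2&b_3&\dots\\
\dots&\dots&\dots&\dots
\end{pmatrix}
\]
is a Jacobi matrix whose coefficients $a_n>0$, $b_n\in\bbR$ satisfy $a_n\to1$, $b_n\to0$. Write $\mu$ for the spectral measure of $\delta_1$, $\mu'$ for its a.c.~density, and $E_j$ for the eigenvalues of $J$ outside $[-2,2]$. The Szeg\H o integral and the Lieb-Thirring sum of order $s\ge0$ are
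\[
Z_s(J)\equiv-\int_{-2}^2\ln(\mu'(x))(4-x^2)^{s-1/2}\,dx,\qquad
L_s(J)\equiv\sum_j(|E_j|-2)^{s+1/2}.
\]
Both take values in $(-\infty,\infty]$, and we want to decide from the coefficients when they are finite.

Let $\partial u_n\equiv u_{n+1}-u_n$ and
\[
r_n\equiv b_n^4-2(\partial b_n)^2-8(\partial a_n)^2+4(a_n^2-1)(b_n^2+b_nb_{n+1}+b_{n+1}^2).
\]
Zlato\v s \cite[Theorem 1]{Z1} proved for $a_n-1\in\ell^3$ that $L_2(J)=\infty$ unless $\sum r_n$ exists in $[-\infty,\infty)$, and that $Z_2(J)=\infty$ unless it exists in $(-\infty,\infty]$. We replace these two tests by necessary and sufficient conditions, and do so for all $s\ge0$.

Extend $a_n-1$ and $b_n$ by zero to $\bbZ$, and let $\hat u(\xi)\equiv\sum_nu_ne^{in\xi}$. Let $\cH^r$ consist of the sequences $u$ tending to $0$ at $\pm\infty$ for which the distribution $\hat u$ on $\bbR/2\pi\bbZ$ agrees, away from $0$, with a function satisfying
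\[
[u]_r^2\equiv\int_{-\pi}^\pi|\xi|^{2r}|\hat u(\xi)|^2\,d\xi<\infty .
\]
For $r=0,1,2,\dots$ this just means $\partial^ru\in\ell^2$, while $\cH^{-1}=\partial\ell^2$. Put
\[
X_s\equiv\begin{cases}\ell^{s+1}\cap\cH^{s-1}&\text{if }s\ge1,\\ \ell^{s+1}+\cH^{s-1}&\text{if }0\le s<1.\end{cases}
\]
Also, let $l_n$ be the least integer $l\ge1$ (or $\infty$ if there is none) such that
\begin{equation}\label{ln}
\sum_{n-l\le i<j\le n+l}(b_{i+1}+\dots+b_j)^2\ge1 .
\end{equation}
With $t_+\equiv\max\{t,0\}$, we prove two main theorems.

\begin{theorem}\label{T1}
Let $s\ge0$.
\begin{enumerate}
\item[(i)] Assume $a_n-1\in\ell^{s+1}$. Then $L_s(J)<\infty$ if and only if $\sum_{n\ge1}l_n^{-2s-2}<\infty$.
\item[(ii)] Assume $(a_n-1)_+\in\ell^{s+1}$. Then $Z_s(J)<\infty$ if and only if $a_n-1,b_n\in X_s$, and in that case also $L_s(J)<\infty$.
\end{enumerate}
\end{theorem}

{\it Remarks.} 1. For $a_n\equiv1$ and $s=1$, part (ii) says that $Z_1(J)<\infty$ by itself is equivalent to $b_n\in\ell^2$.

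2. For $s\ge1$, the space $\ell^{s+1}$ in the hypothesis of (ii) cannot be replaced by any larger $\ell^p$. If $a_n=1+n^{-1/(s+1)}$ and $b_n=0$, then $a_n-1\notin X_s$. Yet $a_n\downarrow1$ and $b_n\equiv0$ give even $Z_0(J)<\infty$ (see \cite{DN} and \cite[Theorem 2.4]{Z2}).
\smallskip

When the two quantities are taken together, no hypothesis is needed.

\begin{theorem}\label{T2}
Let $s\ge0$. Then $Z_s(J)$ and $L_s(J)$ are both finite if and only if $a_n-1,b_n\in X_s$.
\end{theorem}

For integer $s\ge1$ the condition reads $a_n-1,b_n\in\ell^{s+1}$ and $\partial^{s-1}(a_n-1),\partial^{s-1}b_n\in\ell^2$. In the setting of \cite{Z1} we obtain the following.

\begin{corollary}\label{C3}
Assume $a_n-1\in\ell^3$.
\begin{enumerate}
\item[(i)] If $\sup_N\sum_{n\le N}[|b_n|^3-t(\partial b_n)^2]=\infty$ for some $t>0$, then $L_2(J)=\infty$. When $\partial b_n\in\ell^2$, we have $L_2(J)=\infty$ if and only if $b_n\notin\ell^3$.
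\item[(ii)] $Z_2(J)<\infty$ if and only if $b_n\in\ell^3$ and $\partial a_n,\partial b_n\in\ell^2$.
\end{enumerate}
\end{corollary}

{\it Remark.} This contains \cite[Theorem 1]{Z1}. Indeed,
\[
r_n=-2(\partial b_n)^2-8(\partial a_n)^2+O(|a_n-1|^3+|b_n|^3+|b_{n+1}|^3),
\]
so $L_2(J)<\infty$ forces $r_n\in\ell^1$ or $\sum r_n=-\infty$, and $Z_2(J)<\infty$ forces $r_n\in\ell^1$. On the other hand, for $a_n\equiv1$ and $b_n=n^{-\gamma}$ with $\frac14<\gamma\le\frac13$ we get $L_2(J)=Z_2(J)=\infty$, although $r_n\in\ell^1$.
\smallskip

Let us describe what was known. Theorem \ref{T2} is due to Killip and Simon \cite{KS} for $s=1$ and to Kupin \cite{Ku1} for $s=3$. Sufficient conditions for integer $s$, including the ``if'' part for $s=2$, are in \cite{Ku2}, and \cite{Z1} has the converse for $s=2$ under the assumption $a_n-1,b_n\in\ell^3$. The case $s=0$ is close to results of \cite{DHS,SZ}. Other polynomial weights are treated in \cite{LNS}, and all non-negative ones in \cite{NPVY}, where the condition on the coefficients is in general implicit. We will use the bound of Hundertmark and Simon \cite{HS},
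\begin{equation}\label{HS}
L_s(J)\le c_s\sum_n\big(|a_n-1|^{s+1}+|b_n|^{s+1}\big)\qquad(s\ge0),
\end{equation}
which holds for two-sided matrices too.

The parallel problem on the unit circle has no eigenvalue term; see \cite{BSZ,GZ,Lu}. For a weight with a single zero of integer order, Yan \cite{Y1} proved that the expected conditions are sufficient, and their necessity is the subject of the preprint \cite{P}. For two zeros the conjectured conditions can fail \cite{Y2}. Theorem \ref{T1}(i) is closest to the work of Damanik and Remling \cite{DR}, who control a potential $V$ on intervals determined by the eigenvalues of $-d^2/dx^2\pm V$. The sequence $l_n^{-2}$ is an analog, for potentials of variable sign, of Otelbaev's function (see \cite{FNR}).

Instead of one sum rule of order $s$, we use families of non-negative sum rules, indexed by a distance $\eps$ from $\pm2$, and integrate over $\eps$. Such integration produces fractional Sobolev norms in \cite{KVZ,KT}, and interpolation was used to control the higher order terms of sum rules in \cite{BSZ,Y1}. The main difficulty is to get lower bounds. We obtain them by deforming the coefficients so that a sum rule drops by a definite amount. Since it stays non-negative, it was at least that large to begin with.

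Section \ref{s2} collects the sum rules for finite rank perturbations of the free two-sided matrix, and Section \ref{s3} estimates them uniformly in the rank. The results above are deduced in Section \ref{s4}.

\section{Sum Rules for Two-Sided Jacobi Matrices}\label{s2}

In this section and the next, $H=H_0+V$ acts on $\ell^2(\bbZ)$ by
\[
(H\psi)_n=a_n\psi_{n+1}+b_n\psi_n+a_{n-1}\psi_{n-1},\qquad a_n=1+\alpha_n>0,
\]
where the pair $v=(\alpha,b)$ is finitely supported and $H_0$ corresponds to $v=0$. We put $\|v\|_p^p\equiv\|\alpha\|_p^p+\|b\|_p^p$ and $|\hat v|^2\equiv|\hat\alpha|^2+|\hat b|^2$. Unless indicated otherwise, the constants $c,C>0$ and those in $\lesssim$, $\asymp$ depend only on $s$. Changing $b$ to $-b$ and conjugating by $(-1)^n$ turns $H$ into $-H$; this is what ``by symmetry'' will refer to.

Write $z=\zeta+\zeta^{-1}$ with $|\zeta|\le1$ and $\sqrt{z^2-4}=\zeta^{-1}-\zeta$. Let $G\equiv(H-z)^{-1}$ and $G_0\equiv(H_0-z)^{-1}$, so that $(G_0)_{n,k}=-\zeta^{|n-k|}/\sqrt{z^2-4}$. Define
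\[
\Delta(z)\equiv\det(1+VG_0),\qquad A(z)\equiv\Delta(z)\prod_na_n^{-1}.
\]
We need the following standard facts \cite[Chapter 10]{T}. For $\zeta\ne0,\pm1$, the solution of $Hu=zu$ which equals $\zeta^n$ near $+\infty$ equals $A\zeta^n+B\zeta^{-n}$ near $-\infty$, and $|A|^2=1+|B|^2$ if $|\zeta|=1$. The function $(1-\zeta^2)A$ is a polynomial in $\zeta$. Its zeros in $|\zeta|<1$ are simple and correspond to the eigenvalues $E_j$ of $H$.

Let $N(x)$ count the eigenvalues above $x$ when $x>2$, and those below $x$ when $x<-2$. As in \cite{NPVY}, introduce the positive measure
\[
d\nu(x)\equiv\sqrt{|x^2-4|}\,dx\cdot\begin{cases}\pi^{-1}\ln|A(x+i0)|&\text{if }|x|<2,\\ N(x)&\text{if }|x|>2,\end{cases}
\]
and let $\Phi(z)\equiv\int(x-z)^{-1}d\nu(x)$. Put
\[
\cE_s(H)\equiv\int|x^2-4|^{s-1}d\nu(x)=\cZ_s(H)+\cL_s(H),
\]
where the two terms are the integrals over $|x|<2$ and $|x|>2$. Then $\cL_s(H)\asymp L_s(H)$ when $\|H\|\le4$.

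\begin{lemma}\label{L4}
With the branches of the logarithms that are real at $\infty$,
\begin{align}
\Phi(z)&=\sqrt{z^2-4}\,\log A(z)+z\sum_n\ln a_n+\sum_nb_n\label{Phi1}\\
&=\sqrt{z^2-4}\,\big[\log\Delta(z)-\Tr(VG_0)\big]+2\zeta\sum_n(\ln a_n-\alpha_n).\label{Phi2}
\end{align}
Moreover,
\begin{gather}
\cE_1(H)=\sum_n\big(\tfrac12b_n^2+a_n^2-1-2\ln a_n\big),\label{KS}\\
\cZ_0(H)=\cL_0(H)-\sum_n\ln a_n.\label{C0}
\end{gather}
\end{lemma}

{\it Remark.} These are two-sided forms of identities from \cite{KS,NPVY}.

\begin{proof}
The right side of \eqref{Phi1} is analytic off $[-\|H\|,\|H\|]$ and has at most logarithmic singularities there. Since $\arg A(x+i0)=\pm\pi N(x)$ for $\pm x>2$, its imaginary part at $x+i0$ is $\pi\nu'(x)$. It vanishes at $\infty$ because
\[
\log\Delta(z)=-z^{-1}\Tr V-\tfrac12z^{-2}\Tr(H^2-H_0^2)+O(z^{-3}).
\]
Cauchy's formula gives \eqref{Phi1}, and the coefficient of $z^{-1}$ gives \eqref{KS}. For \eqref{Phi2} use $\sqrt{z^2-4}\,\Tr(VG_0)=-\sum_n(b_n+2\zeta\alpha_n)$. Finally, \eqref{C0} is Jensen's formula for $A$ in the variable $\zeta$.
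\end{proof}

We also need weights that are not analytic. For $F\in C^1(\bbR)$ let
\[
\tau_F(H)\equiv\int_0^1\Tr\big(VF'(H_0+tV)\big)\,dt .
\]
The letter $D$ will denote a diagonal matrix with entries $D_n\in(0,1]$, all but finitely many equal to $1$, and we put $|D|\equiv\sum_n\ln(1/D_n)$.

\begin{lemma}\label{L5}
\begin{enumerate}
\item[(i)] If $F=0$ on $[-2,2]$, then $\tau_F(H)=\sum_jF(E_j)$.
\item[(ii)] If $\sigma$ is a measure on $[-2,2]$ with bounded density, and its potential $U(x)\equiv\int\ln|x-y|\,d\sigma(y)$ is $C^1$, then
\[
\int\ln|A|\,d\sigma=\tau_U(H)-\sigma(\bbR)\sum_n\ln a_n .
\]
\item[(iii)] With $\tilde H=DHD$ we have $D_n\frac{\partial}{\partial D_n}\tau_F(\tilde H)=2(\tilde HF'(\tilde H))_{n,n}$. In particular, $\tau_F(DHD)\le\tau_F(H)$ if $xF'(x)\ge0$ on $\bbR$.
\end{enumerate}
\end{lemma}

\begin{proof}
For polynomials $\tau_F(H)=\Tr(F(H)-F(H_0))$, so when finitely many coefficients vary,
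\begin{equation}\label{dtau}
d\tau_F(H)=\Tr(F'(H)\,dH).
\end{equation}
Uniform approximation of $F'$ extends this to $F\in C^1$, and (iii) follows. First order perturbation theory gives (i) when $F$ vanishes near $[-2,2]$, and we again approximate. For (ii), note that $\ln|\Delta(y+i\eta)|=\tau_F(H)$ with $F(x)=\ln|x-y-i\eta|$. Integrate this against $d\sigma(y)$ and let $\eta\downarrow0$. The left side converges by dominated convergence, and the right side because the Poisson integrals of $U'$ tend to $U'$ uniformly.
\end{proof}

The last lemma of this section detects a large eigenvalue locally.

\begin{lemma}\label{L6}
Assume $a_n\le2$ and $\|H\|=2+\eta$ with $0<\eta\le2$. Let $\Pi$ be the spectral projection of $H$ for $\{|x|\ge2+\frac\eta2\}$. There is an interval $I$ with $|I|\lesssim\eta^{-1/2}$ such that $\sum_{n\in I}\Pi_{n,n}\ge\frac12$ and the compression of $H$ to $I$ has norm greater than $2$.
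\end{lemma}

\begin{proof}
By symmetry we may assume $H\psi=(2+\eta)\psi$ with $\psi$ real and $\|\psi\|=1$. Let $\chi$ be a tent function on $O(\eta^{-1/2})$ sites with $\|\chi\|_2=1$ and $\|\partial\chi\|_2^2\le\eta/8$, and let $\chi_k$ be its translates. Then $\sum_k\|\chi_k\psi\|^2=1$ and
\[
\sum_k\langle\chi_k\psi,(2+\eta-H)\chi_k\psi\rangle=\|\partial\chi\|_2^2\sum_na_n\psi_n\psi_{n+1}\le\tfrac\eta4 .
\]
So some unit vector $\phi$, living on the support $I$ of one $\chi_k$, has $\langle\phi,(2+\eta-H)\phi\rangle\le\eta/4$. Hence $\langle\phi,H\phi\rangle>2$, and Chebyshev's inequality gives $\frac12\le\langle\phi,\Pi\phi\rangle\le\sum_{n\in I}\Pi_{n,n}$.
\end{proof}

\section{Estimates of the Sum Rules}\label{s3}

In this section $\|v\|_\infty\le\frac12$ and $0<\eps\le1$. We first bound the eigenvalues by the continuous spectrum.

\begin{theorem}\label{T7}
For $s\ge0$ we have $\cL_s(H)\lesssim\cZ_s(H)+\sum_n(\alpha_n)_+^{s+1}$.
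\end{theorem}

\begin{proof}
For $s=0$ this follows from \eqref{C0}, so let $s>0$. Given $\eps\le\frac12$, let $\sigma$ be the average over $r\in[2-2\eps,2-\eps]$ of the arcsine distributions on $[-r,r]$. Its density is at most $C(4-x^2)^{-1/2}$ and vanishes for $|x|>2-\eps$. Its potential $U$ is even and $C^1$, with
\[
U'(x)=\frac1\eps\int_{2-2\eps}^{2-\eps}\frac{\chi_{\{r<x\}}}{\sqrt{x^2-r^2}}\,dr\qquad(x\ge0).
\]
Thus $0\le U'\lesssim\eps^{-1/2}$ on $[0,\infty)$, $U'=0$ on $[0,2-2\eps]$, and $U'(x)\asymp(x-2+\eps)^{-1/2}$ on $[2,4]$.

Let $K\ge1$ be a constant to be chosen. Take an even continuous $\omega:\bbR\to[0,\frac12]$ equal to $0$ for $|x|\le2+K\eps$ and to $\frac12$ for $|x|\ge2+2K\eps$. Put $F_1(x)\equiv\int_0^x\omega U'$ and $F\equiv U-F_1$. By Lemma \ref{L5},
\[
\Theta(H)\equiv\tau_F(H)-\sum_n\ln a_n=\int\ln|A|\,d\sigma-\sum_jF_1(E_j).
\]
We claim that $\Theta(H)\ge0$ whenever $\frac13\le a_n\le1+\eps$ and $|b_n|\le\frac12$.

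Keep $a$ fixed and minimize $\Theta$ over all $b'$ with $|b_n'|\le|b_n|$. It suffices to prove the claim for a minimizer, which we again call $H$. Each $b_n$ may be moved toward $0$, so \eqref{dtau} gives $b_nF'(H)_{n,n}\le0$ for all $n$. Let $\phi$ be multiplication by $\phi_n=e^{-\sqrt\eps\,|n-n_0|}$, and let $T=H-b$. Let $\gamma_\pm\ge0$ be the positive and negative parts of $F'(H)$, and put $f(x)\equiv(|x|-2+2\eps)|F'(x)|\ge0$. Since $\frac12(\phi^2T+T\phi^2)=\cosh(\sqrt\eps)\,\phi T\phi$,
\begin{align*}
0&\ge\Tr\big(\phi^2(H-T)F'(H)\big)\\
&=\Tr\big(\phi^2f(H)\big)+\sum_\pm\Tr\big(\phi\,[2-2\eps\mp\cosh(\sqrt\eps)T]\,\phi\,\gamma_\pm\big).
\end{align*}
From
\[
\langle\psi,(2\mp T)\psi\rangle=\sum_na_n|\psi_{n+1}\mp\psi_n|^2+\sum_n(2-a_n-a_{n-1})|\psi_n|^2
\]
we see that the operator in square brackets is at least $\frac13(2\mp H_0)-C\eps\ge-C\eps\Pi_\pm$. Here $\Pi_\pm$ is the spectral projection for $2\mp H_0\le3C\eps$, whose diagonal entries are $O(\sqrt\eps)$. Both $\|\gamma_\pm\|$ and $\sum_n\phi_n^2$ are $O(\eps^{-1/2})$, so
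\begin{equation}\label{virial}
\sum_n\phi_n^2f(H)_{n,n}\le C\sqrt\eps
\end{equation}
with $C$ independent of $K$ and $n_0$.

Suppose $\|H\|=2+\eta$ with $\eta\ge\eps$. Take $I$ from Lemma \ref{L6} and $n_0\in I$. Then $\phi_n\gtrsim1$ on $I$, and $f(x)\gtrsim\sqrt\eta$ for $2+\frac\eta2\le|x|\le2+\eta$, because $|F'|\ge\frac12|U'|$. So \eqref{virial} gives $\eta\le K\eps$ for an absolute constant $K$, which we now fix. Then all $F_1(E_j)$ vanish and $\Theta(H)=\int\ln|A|\,d\sigma\ge0$, as claimed.

For general $H$ let $D_n=\min\{1,(1+\eps)/a_n\}$. The claim applies to $DHD$, and Lemma \ref{L5}(iii) gives $\Theta(DHD)\le\Theta(H)+2|D|$. Since $F_1(x)\gtrsim(|x|-2)^{1/2}$ for $2+4K\eps\le|x|\le4$, we obtain
\[
\sum_{|E_j|\ge2+4K\eps}(|E_j|-2)^{1/2}\lesssim\int_{|x|\le2-\eps}\frac{\ln|A|\,dx}{\sqrt{4-x^2}}+\sum_n(\alpha_n-\eps)_+ .
\]
Now integrate against $\eps^{s-1}d\eps$ over $(0,\frac12]$.
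\end{proof}

The rest of the section compares $\cE_s(H)$ with the size of $v$ in $X_s$. The next three lemmas serve the case $s>1$. Fix an integer $q>s+1$ and let
\[
R_\eps(x)\equiv\frac{(x^2-4)^{2q}}{(x^2-4)^{2q}+\eps^{2q}}=1+\sum_{j=1}^{4q}\frac{c_j}{x-z_j}.
\]
Here $|z_j^2-4|=\eps$, $|\Ima z_j|\asymp\eps$, and $|c_j|\asymp\eps$. The corresponding sum rule is
\begin{equation}\label{Sigma}
0\le\Sigma_\eps(v)\equiv\int R_\eps\,d\nu=\cE_1(H)+\sum_jc_j\Phi(z_j).
\end{equation}
Let $v^\lambda$ be obtained by replacing each entry of $v$ by the nearest point of $[-\lambda,\lambda]$, and let $m(\lambda)$ be the number of entries of modulus greater than $\lambda$.

\begin{lemma}\label{L8}
For all but finitely many $\lambda>0$,
\[
m(\lambda)\big(\lambda-C\sqrt{\eps(\lambda+\eps)}\big)\le\frac d{d\lambda}\Sigma_\eps(v^\lambda)\le Cm(\lambda)(\lambda+\eps).
\]
\end{lemma}

\begin{proof}
We may assume $\lambda\le\frac12$. Let $H$ correspond to $v^\lambda$, so $\|V\|\le3\lambda$, and put $\eta=\lambda+\eps$, $y=2+4\eta$. If $\Rea z_j>0$, then $|x-z_j|^{-1}\lesssim\frac\eta\eps(y-x)^{-1}$ on the spectrum of $H$. Also $y-H\ge2+\eta-H_0$, so the diagonal entries of $(y-H)^{-1}$ are at most $\eta^{-1/2}$. The Schwarz inequality now yields
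\[
|G(z_j)_{n,k}|\lesssim\sqrt\eta/\eps,
\]
and by symmetry the same holds if $\Rea z_j<0$. By \eqref{Phi1},
\[
\frac{\partial\Phi}{\partial b_n}=\sqrt{z^2-4}\,G_{n,n}+1,\qquad
\frac{\partial\Phi}{\partial a_n}=2\sqrt{z^2-4}\,G_{n,n+1}+\frac{2\zeta}{a_n}.
\]
So every partial derivative of $\sum_jc_j\Phi(z_j)$ is $O(\sqrt{\eps\eta})$. Exactly $m(\lambda)$ entries move with $\lambda$, and by \eqref{KS} each contributes between $\lambda$ and $6\lambda$ to the derivative of $\cE_1$.
\end{proof}

For $d\ge2$ and pairs $v_i=(\alpha^{(i)},b^{(i)})\in\ell^1$ with matrices $V_i$, define the multilinear forms
\begin{gather*}
\Phi_d(z)\equiv\frac{(-1)^{d-1}}d\Big[\sqrt{z^2-4}\,\Tr(V_dG_0\cdots V_1G_0)+2\zeta\sum_n\alpha^{(1)}_n\cdots\alpha^{(d)}_n\Big],\\
M_d(v_1,\dots,v_d)\equiv\sum_jc_j\Phi_d(z_j)-\lim_{z\to\infty}z\Phi_d(z),
\end{gather*}
and let $M_d(u)\equiv M_d(u,\dots,u)$. If $u$ is finitely supported and $\|u\|_\infty\le\delta\eps$ with $\delta=\delta(s)$ small, expanding \eqref{Phi2} and \eqref{KS} gives
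\begin{equation}\label{series}
\Sigma_\eps(u)=\sum_{d\ge2}M_d(u).
\end{equation}

\begin{lemma}\label{L9}
Let $d\ge3$, $p_i\ge1$, $\sum_ip_i^{-1}=1$, and $P\equiv\prod_i\|v_i\|_{p_i}$. Then $|M_d(v_1,\dots,v_d)|\le C^d\eps^{2-d}P$. If also $d<q$ and all $\hat v_i$ are supported in $[-\rho,\rho]$ with $\rho^2\le\eps$, then
\[
|M_d(v_1,\dots,v_d)|\lesssim(\rho^2/\eps)^{q+1}\eps^{2-d}P .
\]
\end{lemma}

\begin{proof}
Let $g_n=(G_0)_{n,0}$. Then $\|g\|_\infty=|z^2-4|^{-1/2}$, and $\|g\|_1\le4/|\Ima z|$ because $|\Ima z|\le2(1-|\zeta|)|z^2-4|^{1/2}$. In the trace we bound one factor $g$ by its supremum and apply H\"older's inequality with the differences of the indices fixed. This bounds the trace by $3^d\|g\|_\infty\|g\|_1^{d-1}P$, so
\begin{equation}\label{Phid}
|\Phi_d(z)|\le C^d|\Ima z|^{1-d}P\qquad(0<|\Ima z|\le1).
\end{equation}
As $|\lim z\Phi_d(z)|\le P$, the first claim follows. In the second we may therefore assume that $r\equiv(d\rho)^2\le\eps/10$.

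We show that $\Phi_d$ continues analytically to the complement of the set $\{x\in\bbR:2-\frac r4\le|x|\le2\}$. Expand the components of each $v_j$ in exponentials $e^{in\xi_j}$ with $|\xi_j|\le\rho$. Only $\xi_1+\dots+\xi_d=0$ contributes. Put $\eta_0=0$, $\eta_j=\xi_1+\dots+\xi_j$, and $w_j=we^{i\eta_j}$. Then $\Phi_d$ is an integral, with respect to a finite measure, of functions
\begin{equation}\label{symbol}
(\zeta^{-1}-\zeta)\,\frac1{2\pi i}\oint_{|w|=1}\prod_{j=1}^d\frac{\theta_j}{w_j+w_j^{-1}-z}\,\frac{dw}w+2\zeta e_0 .
\end{equation}
Here $\theta_j=1$ if the $j$th factor comes from $b^{(j)}$, and $\theta_j=w_{j-1}+w_j^{-1}$ if it comes from $\alpha^{(j)}$. The number $e_0$ is $1$ if all factors are of the second kind, and $0$ otherwise.

The product in \eqref{symbol} equals $e_0$ both at $w=0$ and at $w=\infty$. Let $\Psi(\zeta)$ be the sum of the residues of the integrand over the set $\{\zeta e^{-i\eta_j}\}_j$. It is analytic in $\zeta\ne0$ and continuous in $\xi$ as long as this set is disjoint from $\{\zeta^{-1}e^{-i\eta_k}\}_k$, that is, for $z\ne\pm2\cos\frac12(\eta_j-\eta_k)$. All residues add up to zero, so $\Psi(1/\zeta)=-\Psi(\zeta)$. Hence \eqref{symbol}, which equals $(\zeta^{-1}-\zeta)\Psi(\zeta)+ze_0$, is invariant under $\zeta\mapsto1/\zeta$. It is thus analytic in $z$ away from these points. Since $|\eta_j-\eta_k|\le d\rho$, the continuation follows.

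The residue theorem now gives
\[
M_d=-\frac1{2\pi i}\sum_\pm\oint_{|z\mp2|=r}R_\eps(z)\Phi_d(z)\,dz .
\]
On these circles $|R_\eps|\lesssim(r/\eps)^{2q}$. Also $|\Phi_d|\lesssim r^{1-d}P$ there, as we see from \eqref{Phid} by averaging the subharmonic function $|\Phi_d|^{1/d}$ over discs of radius $r/2$. So $|M_d|\lesssim(r/\eps)^{2q+2-d}\eps^{2-d}P$.
\end{proof}

Let $Q_{\eps,k}(u)\equiv\int_{-\pi}^\pi\min\{1,\xi^2/\eps\}^k|\hat u(\xi)|^2d\xi$.

\begin{lemma}\label{L10}
If $u$ is finitely supported, then $M_2(u)\asymp Q_{\eps,2q}(u)$. There is $\delta=\delta(s)>0$ such that if $\|u\|_\infty\le\delta\eps$, then for each $t>0$,
\[
|\Sigma_\eps(u)-M_2(u)|\le tQ_{\eps,q}(u)+C_t\,\eps^{2-q}\|u\|_q^q .
\]
\end{lemma}

\begin{proof}
Write $u=(\alpha,b)$ and consider the perturbation $\lambda u$ as $\lambda\downarrow0$. At $x=2\cos\theta$, the first Born approximation gives
\[
2\sin\theta\,|B|=\lambda\,|\hat b(2\theta)+2e^{i\theta}\hat\alpha(2\theta)|+O(\lambda^2).
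\]
So on $(-2,2)$ the density of $\lambda^{-2}\nu$ converges pointwise to that of $\frac1{2\pi}|\hat b(2\theta)+2e^{i\theta}\hat\alpha(2\theta)|^2d\theta$, $0<\theta<\pi$. The cross term is odd under $\theta\mapsto\pi-\theta$. Hence the limit has mass $\frac12\|b\|_2^2+2\|\alpha\|_2^2$, which by \eqref{KS} is the limit of $\lambda^{-2}\nu(\bbR)$. The convergence therefore holds in total variation, and
\[
M_2(u)=\frac1{4\pi}\int_{-\pi}^\pi R_\eps(2\cos\tfrac\xi2)\big(|\hat b|^2+4|\hat\alpha|^2\big)d\xi\asymp Q_{\eps,2q}(u).
\]

Put $Q=Q_{\eps,q}(u)$ and $Y=\eps^{2-q}\|u\|_q^q$. For $d\ge q$, Lemma \ref{L9} gives $|M_d(u)|\le C^d\delta^{d-q}Y$, so these terms of \eqref{series} add up to $O(Y)$ if $\delta$ is small. By Young's inequality, it remains to prove
\begin{equation}\label{GN}
|M_d(u)|\lesssim Q^{1-\vartheta}Y^\vartheta,\qquad\vartheta=\frac{d-2}{q-2},\quad 3\le d<q .
\end{equation}

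Fix a smooth even $\varphi:\bbR\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. The Fourier multipliers $P_\rho$ with symbols $\varphi(\xi/\rho)$, $\rho\le1$, are uniformly bounded on all $\ell^p$. Let $\rho_k=2^{-k}\sqrt\eps$, $u_0=u$, and $u_k=P_{\rho_k}u$ for $k\ge1$. By Lemma \ref{L9},
\[
M_d(u)=\sum_{k\ge0}\big[M_d(u_k)-M_d(u_{k+1})\big].
\]
The $k$th difference is a sum of $d$ terms, each with one argument $u_k-u_{k+1}$ and the others $u_k$ or $u_{k+1}$. The former has frequencies $|\xi|\ge\rho_k/4$. Split each of the others using $P_{\rho_k/4d}$ and $1-P_{\rho_k/4d}$. The term with $d-1$ low frequency arguments vanishes, since its frequencies cannot add up to $0$ modulo $2\pi$.

In each remaining term, all arguments have $\ell^q$ norm $O(\|u\|_q)$. Two of them have frequencies $|\xi|\ge\rho_k/8d$, and so have squared $\ell^2$ norm $O(4^{kq}Q)$. We estimate these two in $\ell^p$, where $\frac1p=\frac{1-\vartheta}2+\frac\vartheta q$, and the rest in $\ell^q$. Since $\frac2p+\frac{d-2}q=1$, Lemma \ref{L9} bounds the term by
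\[
C4^{-k(q+1)}\eps^{2-d}(4^{kq}Q)^{1-\vartheta}\|u\|_q^{2\vartheta+d-2}\le C4^{-k}Q^{1-\vartheta}Y^\vartheta .
\]
Summing over $k$ proves \eqref{GN}.
\end{proof}

For $s<1$ we use instead the quantities
\begin{gather*}
K_\eps(v)\equiv\inf\big\{\eps^{-1}\|f\|_2^2+\|g\|_1+\|w\|_2^2:\ v=f+g+\partial w\big\},\\
k_\eps(H)\equiv\int\frac{d\nu(x)}{|x^2-4|+\eps}.
\end{gather*}
The first makes sense for single sequences as well as pairs, and $K_\eps(u+u')\le2K_\eps(u)+2K_\eps(u')$.

\begin{lemma}\label{L11}
We have $\Ima\Phi(\pm2+i\eps)\lesssim K_\eps(v)+\|v\|_2^2$.
\end{lemma}

\begin{proof}
By symmetry take $z=2+i\eps$. Let $\Lambda=(2+\eps-H_0)^{1/2}$, $\Gamma=\Lambda^{-1}V\Lambda^{-1}$, and $W=\Lambda G_0\Lambda$. Then $\|W\|\le\sqrt2$ and $\Delta=\det(1+\Gamma W)$. Put $\omega\equiv\sum_j\min\{|x_j|,x_j^2\}$, where $x_j$ are the eigenvalues of $\Gamma$. Split $\Gamma=\Gamma'+\Gamma''$ spectrally, with $\Gamma'$ carrying the eigenvalues in $[-\frac14,\frac14]$. In Schatten norms,
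\[
\|\Gamma'\|_2^2+\|\Gamma''\|_1+\operatorname{rank}\Gamma''\lesssim\omega .
\]
We have $\Delta=\Delta'\Delta''$, where
\[
\Delta'=\det(1+\Gamma'W),\qquad\Delta''=\det\big(1+\Gamma''W(1+\Gamma'W)^{-1}\big).
\]
Continue the logarithms from $2+i\infty$ along the vertical ray, on which $\|W\|\le\sqrt2$ still holds. Then $\log\Delta'=\Tr(\Gamma'W)+O(\omega)$ and $\ln|\Delta''|\le C\omega$. Next, $\Delta''$ is the perturbation determinant of the self-adjoint pair $H$, $H_0+\Lambda\Gamma'\Lambda$. It is a product of $\operatorname{rank}\Gamma''$ determinants of rank one perturbations, each with argument in $(-\pi,\pi)$, so $|\arg\Delta''|\lesssim\omega$.

Thus the square bracket in \eqref{Phi2} has real part at most $C\omega$ and imaginary part $O(\omega)$. As $\Ima\sqrt{z^2-4}>0$, we get
\[
\Ima\Phi(z)\lesssim\sqrt\eps\,\omega+\|v\|_2^2 .
\]

Now let $v=f+g+\partial w$, and correspondingly $\Gamma=\Gamma_f+\Gamma_g+\Gamma_{\partial w}$. Taking diagonal entries in an eigenbasis of $\Gamma$ shows $\omega\lesssim\|\Gamma_f+\Gamma_{\partial w}\|_2^2+\|\Gamma_g\|_1$. With $S$ the left shift, $V=\alpha S+S^{-1}\alpha+b$, and multiplication by $\partial w$ is $[S-1,w]S^{-1}$. Since $S$ commutes with $\Lambda$ and
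\[
\|\Lambda^{-1}\delta_n\|^2\le\eps^{-1/2},\qquad\|\Lambda^{-1}\|^2\le\eps^{-1},\qquad\|(S-1)\Lambda^{-1}\|\le1,
\]
we find $\|\Gamma_f\|_2^2\lesssim\eps^{-3/2}\|f\|_2^2$, $\|\Gamma_g\|_1\lesssim\eps^{-1/2}\|g\|_1$, and $\|\Gamma_{\partial w}\|_2^2\lesssim\eps^{-1/2}\|w\|_2^2$. Hence $\sqrt\eps\,\omega\lesssim K_\eps(v)$.
\end{proof}

\begin{lemma}\label{L12}
We have $K_\eps(v)\lesssim k_\eps(H)$.
\end{lemma}

{\it Remark.} The proof starts by removing eigenvalues with a summable perturbation, which is done by other means in \cite{DR}. The identity \eqref{MP} is a relative of the Marchenko--Pastur sum rule of \cite{GNR}.

\begin{proof}
We first find $D$ such that $\tilde H=DHD$ satisfies
\begin{equation}\label{remove}
\|\tilde H\|\le2+\eps,\qquad|D|\lesssim k_\eps(H).
\end{equation}
Let $F$ be even and zero on $[-2,2]$, with $F'(x)=\sqrt{x^2-4}/(x^2-4+\eps)$ for $x>2$. Then $0\le\tau_F(H)\le k_\eps(H)$. For a small $\gamma>0$ and a large $n_1$, minimize $\tau_F(DHD)+\gamma|D|$ over all $D$ with $D_n=1$ for $|n|>n_1$. A minimizer exists and has $\gamma|D|\le k_\eps(H)$. Each $D_n$ with $|n|\le n_1$ may be decreased, so $2(\tilde HF'(\tilde H))_{n,n}\le\gamma$ for these $n$ by Lemma \ref{L5}(iii).

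Suppose $\|\tilde H\|=2+\eta$ with $\eta>\eps$, and take $I$ from Lemma \ref{L6}. Off the support of $v$ we have $\tilde a_n\le1$ and $\tilde b_n=0$, so $I$ meets this support. Thus $I\subset[-n_1,n_1]$ if $n_1$ is large, depending on $v$ and $\eps$. Since $xF'(x)\gtrsim\eta^{-1/2}$ for $2+\frac\eta2\le|x|\le2+\eta$, we get $\eta^{-1/2}\lesssim\gamma|I|\lesssim\gamma\eta^{-1/2}$. This is false if $\gamma$ is a small absolute constant, and \eqref{remove} follows. In particular, $\|v-\tilde v\|_1\lesssim k_\eps(H)$.

Put $E=2+2\eps=2\cosh\kappa$, so $\kappa\asymp\sqrt\eps$. We next show
\begin{equation}\label{tilde}
\int\frac{d\tilde\nu(x)}{E^2-x^2}\lesssim k_\eps(H).
\end{equation}
For the part $|x|>2$, use \eqref{remove} and $\tilde N\le N$, which follows from the min-max principle. For $|x|<2$ let $d\sigma=\pi^{-1}\sqrt{4-x^2}\,(E^2-x^2)^{-1}dx$. Then $\sigma(\bbR)\le1$ and
\[
\int\frac{d\sigma(y)}{z-y}=\frac{zE^{-1}\sqrt{E^2-4}-\sqrt{z^2-4}}{E^2-z^2}.
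\]
So the potential $U$ of $\sigma$ is $C^1$, and $xU'(x)\ge0$ on $[-2,2]$. The last inequality is obvious for $|x|>2$. Lemma \ref{L5} gives $\int\ln|\tilde A|\,d\sigma\le\int\ln|A|\,d\sigma+2|D|$, which proves \eqref{tilde}.

It remains to bound $K_\eps(\tilde v)$ by the left side of \eqref{tilde}, and we drop the tildes. As $E>\|H\|$, the solution of $Hu=Eu$ equal to $e^{-\kappa n}$ near $+\infty$ is positive. Write $u_{n+1}/u_n=e^{-\kappa-p_n}$. Then $p_n$ decays exponentially and $\sum_np_n=\ln A(E)$. With $1+x_n=a_ne^{p_n}$ and $1+y_n=a_ne^{-p_n}$ we have
\[
a_n^2-1=x_n+y_n+x_ny_n,\qquad b_n=-e^\kappa x_{n-1}-e^{-\kappa}y_n .
\]
The second equation shows that $x_n,y_n\in(-1,C)$. Summing it and using \eqref{Phi1} gives
\begin{equation}\label{MP}
\int\frac{d\nu(t)}{E-t}=\sum_n\Big(e^\kappa[x_n-\ln(1+x_n)]+e^{-\kappa}[y_n-\ln(1+y_n)]\Big).
\end{equation}
So this integral controls $\|x\|_2^2+\|y\|_2^2$, and hence also $\|\alpha\|_2^2$. It controls $K_\eps(a^2-1+b)$ too, because
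\[
a_n^2-1+b_n=\big[(1-e^\kappa)x_{n-1}+(1-e^{-\kappa})y_n\big]+x_ny_n+\partial x_{n-1}.
\]
By symmetry, $K_\eps(a^2-1-b)\lesssim\int(E+t)^{-1}d\nu(t)$. Since $2\alpha=(a^2-1)-\alpha^2$ and $\|\alpha^2\|_1=\|\alpha\|_2^2$, the lemma follows.
\end{proof}

We can now state the final estimate. Let
\[
\cN_s(v)\equiv\begin{cases}\|v\|_{s+1}^{s+1}+[v]_{s-1}^2&\text{if }s\ge1,\\ \inf\{\|g\|_{s+1}^{s+1}+[h]_{s-1}^2:\ v=g+h\}&\text{if }0\le s<1.\end{cases}
\]

\begin{theorem}\label{T13}
For $s\ge0$ we have $\cE_s(H)\asymp\cN_s(v)$.
\end{theorem}

\begin{proof}
For $s=1$ this is \eqref{KS}.

{\it The case $s>1$.} Since $0<s-1<q$,
\[
\int_0^1\Sigma_\eps(v)\eps^{s-2}d\eps\asymp\cE_s(H),\qquad\int_0^1Q_{\eps,k}(v)\eps^{s-2}d\eps\asymp[v]_{s-1}^2
\]
for $k=q,2q$. If $K$ is a large constant, then Lemma \ref{L8} and $\Sigma_\eps(v^{K\eps})\ge0$ give $\Sigma_\eps(v)\ge\frac12\int_{K\eps}^\infty\lambda m(\lambda)\,d\lambda$. Integrating in $\eps$,
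\begin{equation}\label{lp}
\|v\|_{s+1}^{s+1}=(s+1)\int_0^\infty\lambda^sm(\lambda)\,d\lambda\lesssim\cE_s(H).
\end{equation}
Next take $\delta$ from Lemma \ref{L10}, and put $u=v^{\delta\eps}$ and
\[
Y_\eps\equiv\int_{\delta\eps}^\infty\lambda m(\lambda)\,d\lambda+\eps^{2-q}\|u\|_q^q .
\]
Then $\int_0^1Y_\eps\,\eps^{s-2}d\eps\lesssim\|v\|_{s+1}^{s+1}$, because $2<s+1<q$. Also $\|v-u\|_2^2\le2Y_\eps$, and $|\Sigma_\eps(v)-\Sigma_\eps(u)|\lesssim Y_\eps$ by Lemma \ref{L8}. So Lemma \ref{L10} yields
\[
cQ_{\eps,2q}(v)-2tQ_{\eps,q}(v)-C_tY_\eps\le\Sigma_\eps(v)\le C\big(Q_{\eps,q}(v)+Y_\eps\big).
\]
Integrate against $\eps^{s-2}d\eps$, choose $t$ small, and use \eqref{lp}.

{\it The case $0<s<1$.} Let $v=g+h$. Splitting $g$ at the height $\eps$ and $h$ at the frequency $\sqrt\eps$ gives
\[
K_\eps(v)\lesssim\sum\min\{|g_n|,\eps^{-1}g_n^2\}+\int_{-\pi}^\pi\frac{|\hat h(\xi)|^2}{\xi^2+\eps}\,d\xi,
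\]
so $\int_0^1K_\eps(v)\eps^{s-1}d\eps\lesssim\cN_s(v)$. Entrywise $v_n^2\le4|g_n|^{s+1}+4h_n^2$, so also $\|v\|_2^2\lesssim\cN_s(v)$. Therefore Lemma \ref{L11} shows
\[
\cE_s(H)\lesssim\sum_\pm\int_0^1\Ima\Phi(\pm2+i\eps)\,\eps^{s-1}d\eps\lesssim\cN_s(v).
\]

For the converse let $\eps_j=2^{-j}$ and $k_j=k_{\eps_j}(H)$, $j\ge0$. The $k_j$ increase, $\sum_j\eps_j^sk_j\lesssim\cE_s(H)<\infty$, and $\|v\|_2^2\lesssim k_0$ by \eqref{KS}. Let $f_j$ be the first summand in a decomposition of $v$ provided by Lemma \ref{L12} with $\eps=\eps_j$. Put $f_{-1}=v$ and $u_j=f_{j-1}-f_j$. Then $v=\sum_{j\ge0}u_j$ in $\ell^2$, and
\[
\eps_j^{-1}\|u_j\|_2^2+\min\{\|g\|_1+\|w\|_2^2:\ u_j=g+\partial w\}\lesssim k_j .
\]
The minimum is attained, by Fatou's lemma. This is the minimization problem of total variation denoising, and we use a familiar property of it: for a minimizer, $g_n$ and $\partial w_n$ never have opposite signs. Indeed, suppose $g_n>0$ and add $t(\delta_{n+1}-\delta_n)$ to $w$, with $t>0$ small. This does not increase $\|g\|_1$ and changes $\|w\|_2^2$ by $2t\,\partial w_n+2t^2$, so $\partial w_n\ge0$. The case $g_n<0$ is the same.

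Hence the minimizers $g_j,w_j$ satisfy $|g_j|,|\partial w_j|\le|u_j|$ entrywise, and
\begin{equation}\label{Jmethod}
\sum_j\eps_j^s\big(\|g_j\|_1+\eps_j^{-1}\|g_j\|_2^2+\|w_j\|_2^2+\eps_j^{-1}\|\partial w_j\|_2^2\big)\lesssim\cE_s(H).
\end{equation}
If $t_j\ge0$ and $\sum_j\eps_j^s(t_j+\eps_j^{-1}t_j^2)=\lambda^{s+1}$, then $\sum_jt_j\lesssim\lambda$. To see this, use the linear terms for $\eps_j\ge\lambda$ and the Schwarz inequality for $\eps_j<\lambda$. Applying this to each entry gives $\|\sum_j|g_j|\,\|_{s+1}^{s+1}\lesssim\cE_s(H)$. Similarly, $\sum_j\eps_j^{1-s}(\eps_j+\xi^2)^{-1}\lesssim|\xi|^{-2s}$ and the Schwarz inequality give
\[
|\xi|^{2s}\Big(\sum_j|\hat w_j(\xi)|\Big)^2\lesssim\sum_j\eps_j^s(1+\eps_j^{-1}\xi^2)|\hat w_j(\xi)|^2 .
\]
So $[\sum_j\partial w_j]_{s-1}^2\lesssim\cE_s(H)$ by \eqref{Jmethod}, and $\cN_s(v)\lesssim\cE_s(H)$.

{\it The case $s=0$.} Lemma \ref{L12} gives $K_\eps(v)\lesssim\cE_0(H)$ for all $\eps$. Pointwise limits of the decompositions along a sequence $\eps\to0$ yield $\cN_0(v)\lesssim\cE_0(H)$.

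Conversely, let $v=g+\partial w$. Summation by parts, as in \cite{DHS}, gives
\[
|\langle\psi,V\psi\rangle|\le\tfrac12\|\partial\psi\|^2+\langle\psi,W\psi\rangle
\]
for a sequence $W\ge0$ with $\|W\|_1\lesssim\|g\|_1+\|w\|_2^2$. So $H-2\le\frac12(H_0+2W-2)$, and \eqref{HS} and symmetry imply $\cL_0(H)\lesssim\cN_0(v)$. Finally, $|\sum_n\ln a_n|\le\|g\|_1+C\|v\|_2^2$ and, as before, $\|v\|_2^2\lesssim\cN_0(v)$. So \eqref{C0} bounds $\cZ_0(H)$.
\end{proof}

\section{Spectral Consequences}\label{s4}

We return to the one-sided matrix $J$ and let $v=(a_n-1,b_n)$, extended by zero to $\bbZ$. Let $J^{(n)}$ be $J$ without its first $n$ rows and columns. Let $J_n$ and $H_n$ be the one-sided and two-sided matrices given by $v\chi_{[1,n]}$.

\begin{lemma}\label{L14}
Finiteness of $Z_s(J)$, and that of $L_s(J)$, is unchanged when $J$ is replaced by $J^{(n)}$. If $\|v\|_\infty\le\frac14$, then the following hold.
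\begin{enumerate}
\item[(i)] $2\pi\cZ_s(H_n)\le Z_s(J)+C$ and $\cL_s(H_n)\lesssim L_s(J)+1$.
\item[(ii)] If finitely supported pairs $v_k$ converge to $v$ uniformly and their matrices have bounded $\cE_s$, then $Z_s(J)$ and $L_s(J)$ are finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The statements about eigenvalues follow from the min-max principle. For (i), note that $H_n$ is a perturbation of rank at most $4$ of the direct sum of a compression of $J$ and two free matrices.

Let $M$ be the Stieltjes transform of a probability measure on $[-4,4]$. Then $\log[(4-z)M(z)]=\int_{-4}^4(t-z)^{-1}\xi(t)\,dt$ with $0\le\xi\le1$. The Hilbert transform is bounded on $L^3$ and $(4-x^2)^{s-1/2}\in L^{3/2}(-2,2)$, so
\begin{equation}\label{logM}
\int_{-2}^2\big|\ln|M(x+i0)|\big|\,(4-x^2)^{s-1/2}dx\le C .
\end{equation}
The same holds on larger intervals, with larger constants. In particular, $Z_s\ge-C$ for all Jacobi matrices of norm at most $4$.

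Let $\mu^{(n)}$ be the spectral measure of $J^{(n)}$, $p_{n-1}$ the orthonormal polynomial of degree $n-1$ for $\mu$, and $G^J=(J-x-i0)^{-1}$. Iterating $\mu'=a_1^2|G^J_{1,1}|^2(\mu^{(1)})'$ gives, a.e.,
\[
\mu'=a_n^2|G^J_{1,n}|^2(\mu^{(n)})'=a_n^2\,p_{n-1}^{-2}\,|G^J_{n,n}|^2(\mu^{(n)})' .
\]
With \eqref{logM}, this proves the first claim. The matrix $J_n$ has the same $a_n$ and $p_{n-1}$, and $J_n^{(n)}$ is free. Comparing the two formulas, we get $Z_s(J_n)\le Z_s(J)+C$ when $\|v\|_\infty\le\frac14$.

Now let $H$ be as in Section \ref{s3}. Let $J_\pm$ be its restrictions to $\{\pm n\ge1\}$, with spectral measures $\mu_\pm$ for $\delta_{\pm1}$. Expressing $G_{0,0}$ and $\mu_\pm'$ through the two Jost solutions gives
\[
|A|^{-2}=4\pi^2a_{-1}^2a_0^2\,|G_{0,0}|^2\mu_+'\mu_-'\qquad\text{on }(-2,2).
\]
By \eqref{logM}, $2\pi\cZ_s(H)=Z_s(J_+)+Z_s(J_-)+O(1)$. For $H=H_n$ we have $J_+=J_n$ and $J_-$ is free, which proves (i).

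In (ii) the same formula shows that the matrices $J_+$ belonging to $v_k$ have bounded $Z_s$. They converge to $J$ in norm. Since $Z_s$ is, up to constants, a relative entropy, it is lower semicontinuous under weak convergence of the spectral measures \cite[Corollary 5.3]{KS}. Hence $Z_s(J)<\infty$.
\end{proof}

The space $X_s$ is shift invariant and contains all finitely supported sequences. So in Theorems \ref{T2} and \ref{T1}(ii) we may assume $\|v\|_\infty\le\frac14$.

\begin{proof}[Proof of Theorem \ref{T2}]
If $Z_s(J)$ and $L_s(J)$ are finite, then $\cN_s(v\chi_{[1,n]})$ is bounded by Lemma \ref{L14}(i) and Theorem \ref{T13}. Taking weak limits (of both summands if $s<1$) gives $v\in X_s$.

Conversely, let $v\in X_s$. By Lemma \ref{L14}(ii) and Theorem \ref{T13}, it suffices to approximate $v$ uniformly by finitely supported pairs with bounded $\cN_s$. Let $P_\rho$ be as in the proof of Lemma \ref{L10}.

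If $s\ge1$, then $v-P_\rho v$ lies in $\ell^2$, has bounded $\cN_s$, and tends to $v$ uniformly as $\rho\to0$. Its truncations converge in $\ell^2$, hence in $\|\cdot\|_{s+1}$ and $[\,\cdot\,]_{s-1}$.

If $s<1$, write $v=g+h$ and truncate $g$. Approximate $h$ by $h-P_\rho h$, which equals $\partial w$ for some $w\in\ell^2$, and truncate $w$. This works because $\|\partial w\|_\infty\lesssim[\partial w]_{s-1}\lesssim\|w\|_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(ii) If $Z_s(J)<\infty$, then $\cL_s(H_n)$ is bounded by Lemma \ref{L14}(i) and Theorem \ref{T7}. So $L_s(J)<\infty$ by Lemma \ref{L14}(ii). The rest is Theorem \ref{T2}.

(i) For $n\le0$ we have $l_n>|n|$, so the sum may be taken over $\bbZ$. We will show that for each $t>0$,
\begin{equation}\label{crit}
L_s(H_0+tb)<\infty\iff\sum_nl_n^{-2s-2}<\infty .
\end{equation}
This suffices. Indeed, let $H=H_0+V_\alpha+b$ be the two-sided matrix given by $v$. Then $L_s(H)$ and $L_s(J)$ are finite together, and
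\[
H=\tfrac12(H_0+2b)+\tfrac12(H_0+2V_\alpha),\qquad H_0+\tfrac12b=\tfrac12H+\tfrac12(H_0-V_\alpha).
\]
By Weyl's inequalities, $L_s$ of the mean of two operators is at most the sum of their $L_s$. Also, $L_s(H_0+2V_\alpha)$ and $L_s(H_0-V_\alpha)$ are finite by \eqref{HS}.

In proving \eqref{crit} we assume $b\not\equiv0$ and let constants depend on $t$ and $\|b\|_\infty$. Put $\beta_n=\sum_{k\le n}b_k$. For an interval $I$, let $\bar\beta_I$ be the mean of $\beta$ on $I$ and
\[
\Omega(I)\equiv\sum_{i,j\in I,\ i<j}(\beta_j-\beta_i)^2=|I|\sum_{i\in I}(\beta_i-\bar\beta_I)^2 .
\]
This is the sum in \eqref{ln} when $I=[n-l,n+l]$. Note that $\Omega(I)/|I|$ increases with $I$, and that $|l_{n+1}-l_n|\le1$.

Assume the right side of \eqref{crit}. Let $\psi$ be real and supported in $\{|n-k|<l_k/4\}$. If $l_k>4$, then $I=\{|n-k|<l_k\}$ has $\Omega(I)<1$, so
\[
\Big|\sum_nb_n\psi_n^2\Big|=\Big|\sum_{n\in I}(\beta_n-\bar\beta_I)\,\partial(\psi^2)_n\Big|\lesssim l_k^{-1/2}\|\psi\|^{1/2}\|\partial\psi\|^{3/2}.
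\]
Here we used $\|\psi\|_\infty^2\le2\|\psi\|\|\partial\psi\|$. Therefore
\begin{equation}\label{local}
t\Big|\sum_nb_n\psi_n^2\Big|\le\tfrac12\|\partial\psi\|^2+C\sum_nl_n^{-2}\psi_n^2,
\end{equation}
which is trivially true also if $l_k\le4$.

The functions $\theta_k(n)=l_k^{-1/2}(1-4|n-k|/l_k)_+$ satisfy $\sum_k\theta_k(n)^2\asymp1$ and $\sum_k(\partial\theta_k(n))^2\lesssim l_n^{-2}$. The second bound also holds for $\chi_k=\theta_k(\sum_i\theta_i^2)^{-1/2}$. For an arbitrary real $\psi\in\ell^2$, apply \eqref{local} to $\chi_k\psi$ and sum, using
\[
\sum_k\|\partial(\chi_k\psi)\|^2=\|\partial\psi\|^2+\sum_{n,k}\psi_n\psi_{n+1}(\partial\chi_k(n))^2 .
\]
This proves \eqref{local} for all $\psi$. Thus $H_0\pm tb-2\le\frac12(H_0+Cl^{-2}-2)$, and \eqref{HS} gives $L_s(H_0+tb)<\infty$.

For the converse we use polarization, as in \cite{MV}. Suppose that the compression of $H_0+tb$ to the concentric triple $3I$ of an interval $I$ has norm at most $2+|I|^{-2}$. Testing on $\psi_n$ and $(-1)^n\psi_n$, we get
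\[
t\Big|\sum_nb_n\psi_n^2\Big|\le\|\partial\psi\|^2+|I|^{-2}\|\psi\|^2\lesssim\|\partial\psi\|^2
\]
for $\psi$ supported in $3I$. So $|\sum_nb_n\psi_n\phi_n|\lesssim\|\partial\psi\|\|\partial\phi\|$ for all such $\psi,\phi$. Choose $\phi=1$ on $I$ with $\|\partial\phi\|^2\lesssim|I|^{-1}$, and $\psi$ supported in $I$ with $\partial\psi=(\beta-\bar\beta_I)\chi_I$. Then $\sum_nb_n\psi_n\phi_n=-\|\partial\psi\|^2$, and we conclude that $\Omega(I)\le C_1$ for a constant $C_1$.

If $l_n\le l$ and $K$ is a large fixed integer, then $I=[n-Kl,n+Kl]$ has $\Omega(I)\ge\frac{2Kl+1}{2l+1}>C_1$. So the compression to $3I$ has norm greater than $2+cl^{-2}$. Selecting among these tripled intervals a maximal family of disjoint and non-adjacent ones, we obtain from the min-max principle
\[
\#\{n:l_n\le l\}\lesssim l\cdot\#\{j:|E_j(H_0+tb)|>2+cl^{-2}\}.
\]
Multiplying by $l^{-2s-2}$ and summing over $l=1,2,4,\dots$ gives $\sum_nl_n^{-2s-2}\lesssim L_s(H_0+tb)$.
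\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
Part (ii) is Theorem \ref{T1}(ii) with $s=2$. In (i), assume $b\not\equiv0$ and $L_2(J)<\infty$, so that $\sum_nl_n^{-6}<\infty$. Constants may again depend on $\|b\|_\infty$. Let
\[
m_n\equiv\sup_{j\ge1}\frac1j\sum_{k=n-j}^{n-1}|\partial b_k| .
\]
For an integer $1\le h\le l_n/2$, the number $h^{-2}\sum_{i=0}^{h-1}(\beta_{n-i}-\beta_{n-h-i})$ is a weighted mean of $b_{n-2h+2},\dots,b_n$. So it differs from $b_n$ by at most $2(h-1)m_n$. By the Schwarz inequality and the definition of $l_n$, it is $O(h^{-3/2}l_n^{-1/2})$.

Take for $h$ the number $\min\{l_n/4,\,l_n^{-1/5}m_n^{-2/5}\}$ rounded up. This gives
\[
|b_n|\lesssim l_n^{-2}+l_n^{-1/5}m_n^{3/5}
\]
when $l_n\ge4$, and the bound is trivial otherwise. Hence $|b_n|^3\le\eta m_n^2+C_\eta l_n^{-6}$ for each $\eta>0$. The Hardy--Littlewood maximal inequality gives $\sum_{n\le N}m_n^2\lesssim\sum_{n\le N}(\partial b_n)^2$, so the supremum in (i) is finite for every $t>0$. The second statement in (i) follows from the first and \eqref{HS}.
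\end{proof}

\end{document}
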